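\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfF}{\mathbf{F}}
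\newcommand{\bprod}{\sideset{}{^{\mathrm b}}\prod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{A Madsen--Weiss theorem for Riemann surfaces of infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, in every degree, the integral homology of the Teichm\"uller modular group (the quasiconformal mapping class group) of the Loch Ness monster surface with its periodic complex structure. In positive degrees it is a symmetric algebra, generated by one rational vector space of continuum dimension for each Miller--Morita--Mumford class. More generally, for the Riemann surface obtained by placing a handle on each edge of a leafless tree of bounded valence, the pure modular group has the homology of an explicit infinite loop space, built from the Madsen--Tillmann spectrum and the uniformly finite homology of the tree. Every infinite-type surface without boundary or planar ends carries a complex structure covered by these results. In particular we determine the abelianisations of these groups and show that their second homology detects amenability. We also prove that, for the Loch Ness monster, all of this homology vanishes in the topological mapping class group.
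\end{abstract}
\maketitle

\section*{Introduction}

The theorem of Madsen and Weiss \cite{MW07} identifies the homology of the mapping class group of a compact surface, in degrees that are small compared with the genus, with that of the infinite loop space $\Omega^\infty_0\MT$, where $\MT=\mathbf{MTSO}(2)$. Rationally, this is the symmetric algebra on one generator in each positive even degree, dual to the Miller--Morita--Mumford classes $\kappa_i$. One would like to know what replaces this theorem when the genus is infinite. The basic case is the Loch Ness monster $L$, the surface of infinite genus with one end. Its topological mapping class group $\Map(L)$ has uncountable abelianisation \cite{Domat}, and Palmer and Wu \cite{PWunc} proved that its homology is uncountable in every positive degree. They also showed that compactly supported classes, such as the duals of the $\kappa_i$, vanish in it with field coefficients \cite{PWsupp}. These results show that the homology is large, but they do not determine it. Complete calculations are available for certain surfaces with uncountably many ends, whose mapping class groups are acyclic \cite{PWhom}, and for certain countable groups of asymptotically rigid mapping classes, which recover the stable homology \cite{FK09,ABFPW}.

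In this paper we give a complete answer for the mapping class group of Teichm\"uller theory. For a Riemann surface $X$, let $\Mod(X)\subseteq\Map(X)$ be its \emph{modular group}, the group of homotopy classes of quasiconformal self-homeomorphisms. Let $\PMod(X)$ be the subgroup fixing each end. In finite type these are the usual mapping class groups. For the surfaces considered here they are uncountable, and we are not aware of an earlier calculation of their homology.

Our proofs take as input Harer's stability theorem \cite{Harer}, the Madsen--Weiss theorem, and the spaces of manifolds of Galatius and Randal-Williams \cite{GRW}. The local-to-global argument is a uniformly bounded relative of the scanning arguments of Segal and McDuff \cite{Segal,McDuff}, now known as non-abelian Poincar\'e duality. The answer is expressed through the uniformly finite homology of Block and Weinberger \cite{BW92}. The closest precedent for its form is Li's theorem on topological full groups \cite{Li}, where the sphere spectrum plays the role of $\MT$; we do not use that theorem.

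\subsection*{The Loch Ness monster.}

We give $L$ its periodic complex structure, obtained by gluing a chain of identical two-holed tori and capping off with a disc. Up to quasiconformal equivalence, this is the curve $y^2=\prod_{n\geq0}(1-z/2^n)$. Write $\fc$ for the cardinality of the continuum, and set
\[
V=\frac{\{\text{bounded sequences of integers}\}}{\{\text{sequences of integers with bounded partial sums}\}}.
\]
This is a rational vector space of dimension $\fc$ (Proposition \ref{prop:uf}). Let $V[n]$ denote a copy of $V$ in degree $n$.

\begin{athm}\label{thm:A}
There is an integral homology equivalence $B\Mod(L)\to\prod_{i\geq1}K(V,2i)$. Hence, in positive degrees,
\[
H_*(\Mod(L);\bZ)\;\cong\;\Sym^*_\bQ\bigl(V[2]\oplus V[4]\oplus V[6]\oplus\cdots\bigr).
\]
In particular $\Mod(L)$ is perfect, its homology vanishes in odd degrees, $H_2\cong V$ and $H_4\cong V\oplus\Sym^2_\bQ V$.
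\end{athm}

\begin{rem}
Thus Mumford's conjecture holds for $L$ with $\bQ$ replaced by $V$, and it holds \emph{integrally}. The generators $V[2i]$ are detected by a class $\kappa_i\in H^{2i}(\Mod(L);V)$ that measures the \emph{density} of Miller--Morita--Mumford numbers along the surface; see Remark \ref{rem:density}.
\end{rem}

\begin{rem}
By the universal coefficient theorem, $\Mod(L)$ is acyclic with finite coefficients. The group $H^n(\Mod(L);\bZ)$ is a rational vector space of dimension $2^\fc$ for odd $n\geq3$, and is zero for all other $n>0$. Compare the question on cohomology in \cite[\S7.2]{PWunc}.
\end{rem}

\subsection*{Surfaces modelled on trees.}

Let $T$ be an infinite tree of bounded valence that is either a ray or has no leaves. Replace each vertex of valence $d$ by a sphere with $d$ holes and each edge by a torus with two holes. Give the resulting surface a metric in which these parts are copies of finitely many models, and let $X_T$ be the underlying Riemann surface. Its quasiconformal class depends only on $T$. The ray gives $L$, and the line gives the infinite cyclic cover of a closed surface of genus at least two. By the classification of surfaces, every infinite-type surface without boundary or planar ends is homeomorphic to some $X_T$.

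\begin{defn}
Write $\ell^\infty(I)$ for the group of bounded functions $I\to\bZ$, and $T^0,T^1$ for the sets of vertices and edges of $T$. Orient the edges, let $\partial\colon\ell^\infty(T^1)\to\ell^\infty(T^0)$ be the simplicial boundary map, and set
\[
V_T=\operatorname{coker}\partial,\qquad \Phi_T=\ker\partial .
\]
These are the uniformly finite homology groups $H_0^{\mathrm{uf}}(T;\bZ)$ and $H_1^{\mathrm{uf}}(T;\bZ)$.
\end{defn}

The group $V_T$ is a rational vector space, equal to $V$ for the ray. The group $\Phi_T$ of bounded integer flows is free abelian (Proposition \ref{prop:uf}). Recall that a map is \emph{acyclic} if it induces an isomorphism on homology for every local coefficient system on its target.

\begin{athm}\label{thm:B}
Let $J$ be a basis of $\Phi_T$. There is an acyclic map
\[
B\PMod(X_T)\longrightarrow \prod_{i\geq1}K(V_T,2i)\;\times\;\sideset{}{'}\prod_{J}\Omega^{\infty-1}\MT ,
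\]
where $\prod'$ denotes the colimit of the products over finite subsets of $J$.
\end{athm}

\begin{acor}\label{cor:C}
Let $\Gamma=\PMod(X_T)$.
\begin{enumerate}
\item The commutator subgroup of $\Gamma$ is perfect, and $H_1(\Gamma;\bZ)\cong\Phi_T$. This is free abelian of rank $n-1$ if $X_T$ has $n<\infty$ ends, and of rank $\fc$ otherwise.
\item We have $H_2(\Gamma;\bZ)\cong V_T\oplus\Lambda^2\Phi_T$. This has a non-zero divisible subgroup if and only if $T$ is amenable.
\item The rational homology of $\Gamma$ is the free graded-commutative algebra on a copy of $V_T$ in each positive even degree and a copy of $\Phi_T\otimes\bQ$ in each odd degree.
\end{enumerate}
\end{acor}

\begin{rem}
There are both amenable and non-amenable trees with a Cantor set of ends. So the answer depends on the complex structure, even among the structures $X_T$ on a fixed surface. Some hypothesis on the complex structure is unavoidable, since an infinite-type Riemann surface may even have a countable modular group \cite{Matsuzaki}.
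\end{rem}

\subsection*{Topological mapping classes.}

We do not determine the homology of $\Map(L)$. However, Theorem \ref{thm:A} allows us to compare it with that of $\Mod(L)$.

\begin{athm}\label{thm:D}
The inclusion $\Mod(L)\subset\Map(L)$ induces the zero map on integral homology in every positive degree.
\end{athm}

Thus none of the densities $\kappa_i$ extends to $\Map(L)$, and no non-zero class constructed in \cite{Domat,PWunc} for $L$ comes from quasiconformal mapping classes.

\subsection*{Outline.}

In \S\ref{s:surfaces} we describe $\PMod(X_T)$ in terms of bi-Lipschitz maps. In \S\ref{s:nets} we prove a contractibility lemma for the ways of cutting $T$ into uniformly bounded pieces, and in \S\ref{s:scanning} we apply the Madsen--Weiss theorem to all the pieces at once. The contractibility lemma is then used twice. In \S\ref{s:source} it assembles the moduli spaces of the pieces into $B\PMod(X_T)$, and in \S\ref{s:target} it assembles their scanning targets into an infinite loop space. Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:C} follow in \S\ref{s:proofs}, and Theorem \ref{thm:D} in \S\ref{s:topological}. Open problems are collected in \S\ref{s:open}. Two appendices contain the facts we need about $V_T$ and $\Phi_T$ and about subsurfaces.

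\section{Surfaces, trees and modular groups}\label{s:surfaces}

\subsection{An embedded model}

Choose a root of $T$, taking the leaf if $T$ is a ray, and picture $T$ as hanging from it. Edges are oriented downwards. Each vertex has at least one and at most $\Delta$ children, which we order. The \emph{level} of an edge is the distance from the root to its lower endpoint.

We thicken $T$ to a flat contractible surface $N$. Take a unit square $Q_e$ for each edge and a rectangle $Q_v$ for each vertex. Using translations, glue the top and bottom sides of $Q_e$ to \emph{attaching intervals} in the rectangles of its upper and lower endpoints. We choose these intervals to be disjoint, and we let the shape of $Q_v$ and the positions of its intervals depend only on the number of children of $v$ and on whether $v$ is the root. Thus there are finitely many types of \emph{tiles} $Q_e,Q_v$. Let $p\colon N\to T$ collapse $Q_v$ to $v$ and project $Q_e$ onto $e$.

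Fix a small $\varepsilon>0$ and write $I^\infty=\operatorname{colim}_n(0,1)^n$. We realise $X_T$ as an oriented surface $S\subset N\times I^\infty$, with the induced metric, such that:
\begin{itemize}
\item over each $Q_e$ it is a copy $w_e$ of a fixed two-holed torus $w$, called the \emph{wall} at $e$;
\item over each $Q_v$ it is a holed sphere depending only on the type of $Q_v$;
\item it is empty over the $2\varepsilon$-neighbourhood of $\partial N$, and over the $2\varepsilon$-neighbourhood of each attaching interval it is the product of a vertical interval with a fixed circle.
\end{itemize}
We also write $p$ for the projection to $T$ of any surface in $N\times I^\infty$.

\subsection{Quasiconformal mapping classes}

\begin{defn}
A homeomorphism $h$ between oriented surfaces in $N\times I^\infty$ is \emph{bounded} if it preserves orientation, is bi-Lipschitz for the path metrics, and has finite \emph{displacement} $\sup_x d_T(ph(x),p(x))$.
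\end{defn}

\begin{lem}\label{lem:bounded}
The group $\Gamma=\PMod(X_T)$ is the group of homotopy classes of bounded homeomorphisms of $S$.
\end{lem}

\begin{proof}
A bounded homeomorphism is quasiconformal and fixes every end. For the converse, cut $S$ along the core of each annular vertex part and along the boundary of each vertex part with at least three holes. The components have negative Euler characteristic and are of finitely many types. Giving each type a hyperbolic metric with geodesic boundary, compatibly with the gluing, produces a complete hyperbolic metric on $S$ that is bi-Lipschitz to the given one. By \cite[Theorem 2]{DE}, a quasiconformal homeomorphism of a hyperbolic surface is homotopic to a bi-Lipschitz one. So it suffices to show that a bi-Lipschitz homeomorphism $f$ of $S$ fixing every end has finite displacement. All constants below depend only on $f$ and $S$.

Since $p\colon S\to T$ is a quasi-isometry, $f$ induces a quasi-isometry of $T$ fixing every end. Call a vertex \emph{special} if it is the root or has valence at least three. In the latter case it is the centre of an ideal tripod, so by the Morse lemma special vertices are moved a bounded distance. Let $\sigma$ be a maximal descending segment or ray with no special vertex in its interior, and let $v$ be its upper endpoint, which is special. By the Morse lemma again, $\sigma$ is mapped into a bounded neighbourhood of itself.

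Let $K\subset S$ be the compact surface of genus $k$ running from the first wall of $\sigma$ to the $k$-th. One boundary circle of $f(K)$ lies near $v$, and the other lies near the $k'$-th edge of $\sigma$ for some $k'$. Remove bounded neighbourhoods of these two places from $S$. Every remaining component is non-compact, except for the one between them, if there is one. The compact connected surface $f(K)$ contains that component and misses the others. Comparing genera shows that $|k-k'|$ is bounded. Hence $f$ moves every wall a bounded distance.
\end{proof}

\section{Nets and bounded products}\label{s:nets}

We identify a topological space with its singular simplicial set.

\subsection{Bounded products}

Let $(K_i)_{i\in I}$ be a family of simplicial sets, each identified with one of finitely many models. Its \emph{bounded product} $\bprod_i K_i\subseteq\prod_iK_i$ consists of the families of simplices that take only finitely many values under these identifications. If all $K_i$ equal $K$, we write $K^{(I)}$. We use the same notation for groups.

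The bounded product is a filtered colimit of finite products: take the colimit, over finite partitions of $I$ refining the partition by models, of the product with one factor for each block. This has the following consequences, where families of maps are also assumed to have finitely many models.
\begin{itemize}
\item Bounded products preserve Kan fibrations and weak equivalences, and commute with homotopy groups.
\item By the K\"unneth theorem, a bounded product of maps that induce isomorphisms on $H_j(-;\bZ)$ for $j\leq k$ has the same property.
\end{itemize}

\subsection{Nets}

\begin{defn}
A set of edges $A\subseteq T^1$ is a \emph{net} if there is an integer $a\geq1$, called a \emph{mesh}, such that every descending path of $a$ edges contains an edge of $A$. The \emph{pieces} of $A$ are the components of the graph obtained from $T$ by deleting the open edges in $A$.
\end{defn}

The pieces of a net have uniformly bounded size, so they are of finitely many types. Each piece is adjacent to at least one \emph{lower edge} in $A$ and, unless it contains the root, to exactly one \emph{upper edge} in $A$. All diagrams below are indexed by the poset of nets, with an arrow $A\to A'$ when $A'\subseteq A$.

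For $m\geq1$, let $D_m$ be the net of edges whose level is a positive multiple of $4m$. Let $B_m$ be the set of edges whose level is within $m$ of a positive multiple of $4m$. Thus $B_m$ is a union of \emph{bands}, separated by gaps of $2m-1$ levels. If $A$ has mesh $a\leq m$, a descending path cannot cross a gap without meeting $A$. So $A\smallsetminus B_m$ is a net, and so is
\[
A^{(m)}=(A\smallsetminus B_m)\sqcup D_m .
\]

\begin{lem}\label{lem:net}
Let $\Xi$ be a set and $x_0\colon T^1\to\Xi$ a function. Let $\cP$ be a non-empty set of functions $x\colon A\to\Xi$ whose domains are nets, ordered by restriction. Suppose that:
\begin{enumerate}
\item $\cP$ is closed under restriction to subnets;
\item for each $x\colon A\to\Xi$ in $\cP$ and all sufficiently large $m$, the function $x^{(m)}\colon A^{(m)}\to\Xi$ equal to $x$ on $A\smallsetminus B_m$ and to $x_0$ on $D_m$ lies in $\cP$.
\end{enumerate}
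Then the nerve of $\cP$ is contractible.
\end{lem}

\begin{proof}
Given a finite subposet, choose $m$ large enough for all of its elements. Then
\[
x\;\geq\;x|_{A\smallsetminus B_m}\;\leq\;x^{(m)}\;\geq\;x_0|_{D_m}
\]
is a zigzag of order-preserving maps from this subposet to $\cP$. It joins the inclusion to a constant map. Every map from a sphere to the nerve factors through a finite subposet.
\end{proof}

\section{Scanning}\label{s:scanning}

Let $Y$ be the colimit over $n$ of the spaces of oriented smooth surfaces in $\bR^2\times(0,1)^{n-2}$ that are closed as subsets of $\bR^n$. It is topologised as in \cite[\S2]{GRW} and based at the empty surface.

Let $W\subset N\times I^\infty$ be a surface that is empty over the $2\varepsilon$-neighbourhood of $\partial N$. Its \emph{scanning map} $s(W)\colon N\to Y$ sends $z$ to the part of $W$ over the open $\varepsilon$-disc around $z$, with that disc stretched onto $\bR^2$ by a fixed radial diffeomorphism. Points within $\varepsilon$ of $\partial N$ are sent to the empty surface. This depends continuously on $W$, and it makes sense with any flat disc in place of $N$. We use the following known results.

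\begin{thm}\label{thm:known}
For each $k$ there is an integer $r(k)\geq1$ for which the following hold.
\begin{enumerate}
\item \textup{(\cite[\S3]{GRW}, \cite{GMTW})} There is a weak equivalence $Y\simeq\Omega^{\infty-2}\MT$. We have $\pi_{-1}\MT=\pi_1\MT=0$ and $\pi_0\MT\cong\bZ$. The group $\pi_j\MT\otimes\bQ$ is $\bQ$ for even $j\geq-2$ and zero otherwise.
\item \textup{(\cite{Harer}; see \cite{Wahl})} Let $\Sigma\subset\Sigma'$ be compact connected oriented surfaces, where $\Sigma$ has non-empty boundary and genus at least $r(k)$. Then $B\Diff_\partial(\Sigma)\to B\Diff_\partial(\Sigma')$ induces an isomorphism on $H_j$ for $j\leq k$.
\item \textup{(\cite{MW07,GMTW})} Scanning closed connected genus-$g$ surfaces in $D^2\times I^\infty$ gives the parametrised Pontryagin--Thom map $B\Diff(\Sigma_g)\to\Omega^2Y\simeq\Omega^\infty\MT$. It lands in the component $1-g\in\bZ$. If $g\geq r(k)$, it induces an isomorphism onto $H_j$ of that component for $j\leq k$.
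\end{enumerate}
Here all diffeomorphisms preserve orientation.
\end{thm}

\subsection{One piece}

For a piece $C$ of a net, let $N_C$ be the union of the tiles of its vertices and edges. This is a disc. Let $\cM(C)$ be the space of compact connected oriented surfaces in $N_C\times I^\infty$ that agree with $S$ over the $2\varepsilon$-neighbourhood of $\partial N_C$ and have no further boundary. Spaces of embeddings in infinite codimension are weakly contractible, so
\[
\cM(C)\simeq\coprod_{g\geq0}B\Diff_\partial(\Sigma_{g,b}),
\]
where $b\geq1$ is the number of edges of the net adjacent to $C$. Each component is aspherical \cite{ES}. Let $\cF(C)$ be the space of maps $N_C\to Y$ that agree with $s(S)$ on $\partial N_C$. Scanning defines a map $s\colon\cM(C)\to\cF(C)$.

\begin{prop}\label{prop:piece}
We have $\cF(C)\simeq\Omega^\infty\MT$; in particular its components are simply connected. There is a bijection $g\colon\pi_0\cF(C)\to\bZ$ such that $g(s(W))$ is the genus of $W$. Let $\cM_r(C)$ and $\cF_r(C)$ denote the unions of the components with $g\geq r$. If $r\geq r(k)$, then $s\colon\cM_r(C)\to\cF_r(C)$ induces an isomorphism on $H_j$ for $j\leq k$.
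\end{prop}

\begin{proof}
Enlarge $N_C$ by the adjacent squares $Q_e$, and over these cap off the boundary circles by fixed discs. Gluing on the scanning maps of the caps gives a homotopy equivalence $\cF(C)\to\Omega^2Y$. Gluing on the caps themselves gives a map from $\cM(C)$ to the space of closed connected surfaces over the enlarged disc, to which Theorem \ref{thm:known}(2) applies. These two maps commute with scanning. The flat structure on the enlarged disc is pulled back along an immersion in the plane, which is regularly homotopic to an embedding. So scanning over it is homotopic to the map of Theorem \ref{thm:known}(3), and the claims follow.
\end{proof}

Suppose that a piece $C$ is obtained by joining pieces $C_1,\ldots,C_n$ along $n-1$ edges, and that we glue elements $\xi_i\in\cF(C_i)$ using $s(S)$ on the connecting squares. The result $\xi$ satisfies
\begin{equation}\label{eq:additive}
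g(\xi)=g(\xi_1)+\cdots+g(\xi_n)+(n-1).
\end{equation}
Indeed, gluing is equivariant for the sum map $\pi_2(Y)^n\to\pi_2(Y)$, and the formula holds for scanning maps of surfaces.

\subsection{All pieces at once}

For a net $A$ and $r\geq1$, take bounded products over the pieces of $A$:
\[
\cM_r(A)=\bprod_C\cM_r(C),\qquad \cF_r(A)=\bprod_C\cF_r(C)\;\subseteq\;\cF(A)=\bprod_C\cF(C).
\]
We regard a vertex of $\cM_r(A)$ as a surface $W\subset N\times I^\infty$, by adding the walls $w_e$ for $e\in A$. We write $W_C$ for its part over $N_C$.

Let $\cF$ be the simplicial set whose $n$-simplices are the maps $\Delta^n\times N\to Y$ that send $\Delta^n\times\partial N$ to the basepoint and have only finitely many different restrictions to tiles. Then $\cF(A)$ is the subset of $\cF$ consisting of the maps that equal $s(S)$ on $Q_e$ for all $e\in A$.

For $A'\subseteq A$ we have inclusions $\cM_r(A)\subseteq\cM_r(A')$ and, by \eqref{eq:additive}, $\cF_r(A)\subseteq\cF_r(A')$. Scanning commutes strictly with these, so we obtain maps
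\begin{equation}\label{eq:main}
\hocolim_A\cM_r(A)\xrightarrow{\;s\;}\hocolim_A\cF_r(A)\longrightarrow\cF .
\end{equation}

\begin{prop}\label{prop:range}
If $r\geq r(k+1)$, the first map in \eqref{eq:main} is a bijection on components and induces an isomorphism on $H_j$ for $j\leq k$, with any local coefficients on its target.
\end{prop}

\begin{proof}
By Proposition \ref{prop:piece} and \S\ref{s:nets}, each map $\cM_r(A)\to\cF_r(A)$ induces isomorphisms on integral homology in degrees at most $k+1$. The components of $\cF_r(A)$ are simply connected, so the same holds in degrees at most $k$, with surjectivity in degree $k+1$, for any local coefficients. Now compare the spectral sequences of the two homotopy colimits.
\end{proof}

\section{The source of the scanning map}\label{s:source}

A \emph{marking} of a vertex $W$ of $\cM_r(A)$ is a homotopy class of bounded homeomorphisms $h\colon W\to S$. By Lemma \ref{lem:bounded}, $\Gamma$ acts freely and transitively on the markings of $W$, if there are any.

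A path in $\cM(C)$ determines an isotopy class of diffeomorphisms between its endpoints, equal to the identity near the boundary. An edge of $\cM_r(A)$ involves only finitely many different paths. It therefore determines a homotopy class of \emph{bounded} homeomorphisms between its endpoints, represented by one that is the identity on the walls of $A$. Thus the markings form a covering $\cE_r(A)\to\cM_r(A)$. These coverings are compatible as $A$ and $r$ vary. So $\hocolim_A\cE_r(A)$ is a principal $\Gamma$-covering of a union of components of $\hocolim_A\cM_r(A)$, which we denote by $M_r$.

\begin{prop}\label{prop:source}
For every $r\geq1$, the space $\hocolim_A\cE_r(A)$ is contractible. Hence $M_r$ is a single component, it is a model for $B\Gamma$, and the inclusion $M_r\subseteq M_1$ is a weak equivalence.
\end{prop}

Let $\Xi$ be the set of homotopy classes of maps $w\to S$, and let $x_0(e)$ be the class of the inclusion of $w_e$. A vertex $(W,h)$ of $\cE_r(A)$ determines a function
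\[
x(W,h)\colon A\longrightarrow\Xi,\qquad e\longmapsto[h|_{w_e}].
\]
It depends only on the component of $(W,h)$. Let $\cP_r(A)$ be the set of functions arising in this way.

We will use the following consequence of the Arzel\`a--Ascoli theorem.
\begin{itemize}
\item[$(*)$] The maps with a given Lipschitz constant between two given compact Riemannian surfaces lie in finitely many homotopy classes.
\end{itemize}
Write $W_C^+$ for the union of $W_C$ with its adjacent walls.

\begin{lem}\label{lem:discrete}
The map $\cE_r(A)\to\cP_r(A)$ is a weak equivalence onto the discrete set $\cP_r(A)$.
\end{lem}

\begin{proof}
The component of $W$ in $\cM_r(A)$ is aspherical, with fundamental group $\bprod_C\pi_0\Diff_\partial(W_C)$. By Lemma \ref{lem:surfaces}(3), an element of this group that gives a homeomorphism of $W$ homotopic to the identity is trivial. So the group acts freely on the markings of $W$, and the components of $\cE_r(A)$ are contractible.

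Now suppose that $x(W,h)=x(W',h')$. Then $f=(h')^{-1}h\colon W\to W'$ is bounded, and its restriction to each wall of $A$ is homotopic to the inclusion. By Lemma \ref{lem:surfaces}(4), for each piece $C$ there is a diffeomorphism $u_C\colon W_C\to W'_C$, equal to the identity near the boundary, such that $u_C\cup\mathrm{id}$ is homotopic to $f|_{W_C^+}$.

We claim that the $u_C$ may be chosen to take finitely many values. Since $f$ has finite displacement, $f(W_C^+)$ and $(W'_C)^+$ lie in a connected union $U_C\subset W'$ of boundedly many pieces and walls. By Lemma \ref{lem:surfaces}(2), the homotopy above may be taken inside $U_C$. Consider the data consisting of $W_C^+$, the pair $(W'_C)^+\subset U_C$, and the homotopy class of $f\colon W_C^+\to U_C$. By $(*)$, these data take finitely many values up to translation. The property required of $u_C$ depends only on these data, which proves the claim.

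The $u_C$ assemble to a bounded homeomorphism $u\colon W\to W'$ that is homotopic to $f$ on each $W_C^+$. Two of these subsurfaces are disjoint or meet in a wall. On a wall, the two homotopies are homotopic relative to their endpoints, by Lemma \ref{lem:surfaces}(1). So they may be adjusted to agree, and $u\simeq f$. Finally, each $u_C$ is induced by a path in $\cM_r(C)$, and we may use only finitely many different paths. This gives an edge of $\cE_r(A)$ joining $(W,h)$ to $(W',hu^{-1})=(W',h')$.
\end{proof}

\begin{lem}\label{lem:insert}
If $x\in\cP_r(A)$, then $x^{(m)}\in\cP_r(A^{(m)})$ for all sufficiently large $m$.
\end{lem}

\begin{proof}
Write $x=x(W,h)$, let $\delta$ be the displacement of $h$, and let $a$ be a mesh for $A$. Take $m>\delta+r+a+2$ and put $A'=A\smallsetminus B_m$. We regard $W$ as a vertex of $\cM_r(A')$. The edges of $A'$ are at distance at least $m$ from those of $D_m$. So, for $e\in D_m$, the subsurface $h^{-1}(w_e)$ lies in the interior of $W_C$, where $C$ is the piece of $A'$ containing $e$.

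\emph{The pattern of the walls.} Consider the disjoint separating subsurfaces of $W$ given by $w_e$ for $e\in A'$ and $h^{-1}(w_e)$ for $e\in D_m$. Each has an upper and a lower side. One of them lies on the lower side of another exactly when the same is true of the corresponding edges of $T$. For two edges of $A'$ this holds in $W$ by construction, and for two edges of $D_m$ it holds because it does in $S$. For one edge of each kind it holds because the distance between them exceeds $\delta$. Hence the complementary regions correspond to the pieces of $A^{(m)}$, with the same adjacent walls on the same sides.

Each region has genus at least $r$. If it is not adjacent to any $h^{-1}(w_e)$ with $e\in D_m$, it is a piece of $W$ for the net $A'$. Otherwise it contains $h^{-1}(w_{e'})$ for $r$ consecutive edges $e'$ running away from $e$ on the appropriate side.

\emph{Re-embedding.} Fix a piece $C$ of $A'$. Isotope the embeddings $h^{-1}|_{w_e}$, for $e\in D_m\cap C$, to disjoint smooth embeddings away from the boundary collar of $W_C$. For each piece $C''\subseteq C$ of $A^{(m)}$, choose an element of $\cM_r(C'')$ with the genus of the corresponding region. Together with the walls $w_e$ for $e\in D_m\cap C$, these form a surface $W'_C$. By the classification of compact surfaces, there is an orientation-preserving diffeomorphism $u_C\colon W'_C\to W_C$, equal to the identity near the boundary, with $u_C|_{w_e}\simeq h^{-1}|_{w_e}$ for each $e\in D_m\cap C$.

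These requirements on $(W'_C,u_C)$ depend only on $W_C$, the set $D_m\cap C$, and the homotopy classes of the maps $h^{-1}|_{w_e}\colon w\to W_C$. By $(*)$, these data take finitely many values. Make one choice for each value. Then the $W'_C$ assemble to a vertex $W'$ of $\cM_r(A^{(m)})$, and the $u_C$ assemble to a bounded homeomorphism $u\colon W'\to W$. By construction $x(W',hu)=x^{(m)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:source}]
By Lemma \ref{lem:discrete}, $\hocolim_A\cE_r(A)$ is weakly equivalent to the nerve of the poset $\coprod_A\cP_r(A)$. This poset is closed under restriction, and it is non-empty because $S\in\cM_r(D_m)$ for large $m$. It is contractible by Lemmas \ref{lem:insert} and \ref{lem:net}. The inclusion $M_r\subseteq M_1$ is covered by a $\Gamma$-equivariant map between these contractible spaces, so it is a weak equivalence.
\end{proof}

\section{The target of the scanning map}\label{s:target}

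Let $\cF^0$ be the component of $s(S)$ in $\cF$. Let $P\simeq\Omega Y$ be the space of maps from the unit square to $Y$ that send its two vertical sides to the basepoint. We base $P$ at $s(S)|_{Q_e}$, which is independent of $e$. For a net $A$, restriction to the squares of $A$ gives a fibration sequence
\begin{equation}\label{eq:fibration}
\cF(A)\longrightarrow\cF\longrightarrow\cB(A):=P^{(A)}.
\end{equation}
The second map is a Kan fibration because a lifting problem for it splits into homotopy extension problems over the discs $N_C$, only finitely many of which are different.

\subsection{Removing the walls}

\begin{prop}\label{prop:target}
For every $r\geq1$, the homotopy fibre of $\hocolim_A\cF_r(A)\to\cF$ over $s(S)$ is contractible. Hence exactly one component maps to $\cF^0$, and it does so by a weak equivalence.
\end{prop}

\begin{proof}
Homotopy colimits over a fixed base commute with homotopy fibres. So the fibre in question is $\hocolim_AH_r(A)$, where $H_r(A)$ is the simplicial set of paths in $\cF$ from $s(S)$ to $\cF_r(A)$. Put $Z=\Omega P$. Restricting paths to the squares of $A$ gives a map $H_r(A)\to Z^{(A)}$, natural in $A$. By \eqref{eq:fibration}, it is a weak equivalence onto a union of components $Z_r(A)\subseteq Z^{(A)}$.

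We identify these components. We have $\pi_0Z\cong\pi_2Y\cong\bZ$, so a component of $Z^{(A)}$ is a bounded function $\varphi\colon A\to\bZ$. A loop on the square $Q_e$ changes the classes of the two adjacent pieces by opposite elements of $\pi_2Y$. Hence, for a suitable choice of generator, the endpoint of a path with invariant $\varphi$ has genus
\begin{equation}\label{eq:flux}
g_\varphi(C)=\#\{\text{edges of }C\}+\varphi(\text{upper edge of }C)-\sum_{e\text{ a lower edge of }C}\varphi(e)
\end{equation}
on the piece $C$. The middle term is omitted if $C$ contains the root. Thus $Z_r(A)$ is defined by the condition that $g_\varphi(C)\geq r$ for all $C$.

It suffices to show that $\hocolim_AZ_r(A)$ is contractible. This is the diagonal of a bisimplicial set whose $n$-th level is the nerve of the poset $\coprod_AZ_r(A)_n$. We apply Lemma \ref{lem:net} to each of these posets, with $\Xi=Z_n$ and $x_0$ the constant loop. The poset contains $x_0|_{D_m}$ for large $m$, and it is closed under restriction by \eqref{eq:additive}. It remains to verify condition (2).

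Let $\varphi\colon A\to\bZ$ satisfy $g_\varphi\geq r$ and $|\varphi|\leq b$. Let $A$ have mesh $a\leq m$, and let $\psi\colon A^{(m)}\to\bZ$ equal $\varphi$ on $A\smallsetminus B_m$ and zero on $D_m$. We must show that $g_\psi(C)\geq r$ for every piece $C$ of $A^{(m)}$, provided $m$ is large. There are three cases.

\emph{No edge adjacent to $C$ lies in $D_m$.} Then $C$ is a piece of $A\smallsetminus B_m$, and $g_\psi(C)\geq r$ by \eqref{eq:additive}.

\emph{The upper edge of $C$ lies in $D_m$.} Then all its lower edges lie in $A$, since $C$ cannot cross a gap between bands. Cut $C$ along the edges of $A$ that it contains. There are at least $\lfloor m/a\rfloor$ of these, since $C$ contains a descending path of $m$ edges. Every resulting part, except the top one, is a piece of $A$ and so has non-negative genus. The top part has at most $\Delta^a$ lower edges. By \eqref{eq:additive} and \eqref{eq:flux},
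\[
g_\psi(C)\geq\lfloor m/a\rfloor-b\Delta^a .
\]

\emph{Some lower edge of $C$ lies in $D_m$.} Then $C$ contains the $m$ edges immediately above that edge. The top vertex of $C$ is fewer than $a$ levels above the band containing them. The lower edges of $C$ that are not in $D_m$ lie above this band, so there are at most $\Delta^a$ of them. By \eqref{eq:flux},
\[
g_\psi(C)\geq m-b(\Delta^a+1).
\]
Both lower bounds exceed $r$ for large $m$.
\end{proof}

\subsection{The homotopy type}

\begin{prop}\label{prop:spectrum}
Let $HV_T$ be the Eilenberg--MacLane spectrum of $V_T$ and let $J$ be a basis of $\Phi_T$. Then
\[
\cF\simeq\Omega^\infty\Bigl((\MT\wedge HV_T)\vee\bigvee_J\Sigma\MT\Bigr).
\]
\end{prop}

\begin{proof}
The definition of $\cF$ makes sense with any based space $Y'$ in place of $Y$. Restricting to all the squares gives a natural fibration sequence
\[
(\Omega^2Y')^{(T^0)}\longrightarrow\cF(Y')\longrightarrow(\Omega Y')^{(T^1)}.
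\]
The functor $\cF(-)$ preserves weak equivalences and commutes with loop spaces up to natural weak equivalence. Applying it to the terms of an $\Omega$-spectrum representing $\Sigma^2\bfE$, we obtain a spectrum $\bfF(\bfE)$ and a natural cofibre sequence
\begin{equation}\label{eq:cofibre}
\bfE^{(T^1)}\longrightarrow\bfE^{(T^0)}\longrightarrow\bfF(\bfE).
\end{equation}
We have $\pi_j\bfE^{(I)}=\ell^\infty(I)\otimes\pi_j\bfE$. As in \eqref{eq:flux}, the first map induces $\partial\otimes\mathrm{id}$, up to an overall sign. By Theorem \ref{thm:known}(1), $\cF\simeq\Omega^\infty\bfF(\MT)$.

The functors $\bfE\mapsto\bfE^{(I)}$ preserve cofibre sequences and filtered homotopy colimits, and hence so does $\bfF$. Therefore $\bfF(\bfE)\simeq\bfE\wedge\bfF(\bS)$, where $\bS$ is the sphere spectrum. By \eqref{eq:cofibre}, $\bfF(\bS)$ is connective. Its homology $\pi_*\bfF(H\bZ)$ is $V_T$ in degree $0$, is $\Phi_T$ in degree $1$, and vanishes in all other degrees.

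By Proposition \ref{prop:uf}, $\Phi_T$ is free and $V_T$ is rational, so that $HV_T$ is a Moore spectrum. Thus $\bfF(\bS)$ is the cofibre of a map $\bigvee_J\bS\to HV_T$ that is zero on homology. Such a map is null-homotopic, so $\bfF(\bS)\simeq HV_T\vee\bigvee_J\Sigma\bS$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:source}, the composite \eqref{eq:main} restricts to a map
\[
B\Gamma\simeq M_1\longrightarrow\cF^0 .
\]
Fix $k$ and take $r\geq r(k+1)$. The inclusion $M_r\subseteq M_1$ is a weak equivalence. The map $M_r\to\cF^0$ factors through the unique component of $\hocolim_A\cF_r(A)$ over $\cF^0$. By Propositions \ref{prop:range} and \ref{prop:target}, it induces isomorphisms on homology in degrees at most $k$, with all local coefficients. Since $k$ is arbitrary, $B\Gamma\to\cF^0$ is acyclic.

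It remains to read off $\cF^0$ from Proposition \ref{prop:spectrum}. The spectrum $\MT\wedge HV_T$ is rational, so it is a product of Eilenberg--MacLane spectra. By Theorem \ref{thm:known}(1), its homotopy groups in positive degrees are $V_T$ in even degrees and zero in odd degrees. So each component of its infinite loop space is equivalent to $\prod_{i\geq1}K(V_T,2i)$. The other summand contributes $\prod'_J\Omega^{\infty-1}\MT$, which is connected since $\pi_{-1}\MT=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For the ray we have $\PMod(X_T)=\Mod(L)$. A sequence $c\in\ell^\infty(T^1)$ is recovered, up to sign, as the sequence of partial sums of $\partial c$. Hence $\Phi_T=0$ and $V_T=V$. The space $\prod_iK(V,2i)$ is a simply connected rational $H$-space. Its reduced integral homology is therefore rational, and is the positive-degree part of the symmetric algebra on its homotopy groups.
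\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
An acyclic map is surjective on fundamental groups, with perfect kernel. Here $\pi_1\cF^0\cong\Phi_T$, which gives (1) by Proposition \ref{prop:uf}. The $H$-space $\Omega^{\infty-1}\MT$ has $\pi_1\cong\bZ$ and $\pi_2=0$, so it is the product of a circle and a $2$-connected space. The K\"unneth theorem now gives the formula in (2). The last claim of (2) follows from Proposition \ref{prop:uf}, since $\Lambda^2\Phi_T$ is free. Part (3) is the Milnor--Moore theorem for the infinite loop space $\cF^0$.
\end{proof}

\begin{rem}\label{rem:density}
The class $\kappa_i$ comes from a map of spectra $\MT\to\Sigma^{2i}H\bZ$ that is non-zero on $\pi_{2i}$. Applying $\bfF$ and truncating gives a map $\bfF(\MT)\to\Sigma^{2i}HV_T$, which is an isomorphism on the summand $V_T\otimes\pi_{2i}\MT$ of $\pi_{2i}$. For $i\geq1$ we obtain a class $\kappa_i\in H^{2i}(\Gamma;V_T)$.

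To evaluate it, fix a net and a closed oriented $2i$-manifold $B$. For each piece $C$, take an $S_C$-bundle over $B$ with trivialised boundary, using finitely many different bundles in all. Gluing these along the walls gives a map $B\to B\Gamma$. By naturality, the value of $\kappa_i$ on $B$ is the class in $V_T$ of the function that assigns the $\kappa_i$-number of the capped-off bundle to one vertex of each piece, and zero to the other vertices. For $L$, every Banach limit defines a homomorphism $V\to\bR$, and hence a real-valued density.
\end{rem}

\section{Passing to the topological mapping class group}\label{s:topological}

In this section $T$ is the ray, so $S=L$. We combine Theorem \ref{thm:A} with an infinite repetition argument in the style of Mather \cite{Mather}; related arguments appear in \cite{PWhom,PWsupp}.

Call a surface a \emph{half-monster} if it is obtained from a closed half-plane by inserting handles into an infinite, locally finite family of disjoint discs in its interior. Any homeomorphism between the boundaries of two half-monsters extends to a homeomorphism between them; see \cite{BM79}.

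\begin{lem}\label{lem:half}
Suppose that $L=H\cup H^-$ is a union of two half-monsters along their boundary. Let $K\subset\Map(L)$ be the group of mapping classes supported in $H$. Then $K\subset\Map(L)$ induces the zero map on reduced integral homology.
\end{lem}

\begin{proof}
The group $\Map(L)$ embeds in $\mathrm{Out}(\pi_1L)$ \cite{Epstein}, and $\pi_1L=\pi_1H*\pi_1H^-$. So an element of $K$ is determined by, and determines, its action on $\pi_1H$, based on $\partial H$. This makes the homomorphisms below well defined.

Model $H$ on the upper half-plane, with small handles at the points of $\bZ\times\bZ_{>0}$. Let $H'\subset H$ be the half-monster over $[-\frac13,\frac13]\times[\frac12,\infty)$. Its complement in $L$ is also a half-monster, so some orientation-preserving homeomorphism $\theta$ of $L$ takes $H$ onto $H'$. Conjugation by $\theta$ gives an injective homomorphism $\sigma\colon K\to K$.

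Let $t\in K$ be horizontal translation by $1$ above height $\frac12$, tapered to the identity on $\partial H$. The subsurfaces $t^i(H')$ form a disjoint, locally finite family. So $\psi(f)=\prod_{i\geq1}t^i\sigma(f)t^{-i}$ defines a homomorphism $\psi\colon K\to K$, and
\[
\sigma(f)=t^{-1}\psi(f)\,t\,\psi(f)^{-1}.
\]
This says that the colimit of $K\xrightarrow{\sigma}K\xrightarrow{\sigma}\cdots$ is binate, so it is acyclic \cite{Berrick}. Every class of positive degree in $H_*(K)$ is therefore killed by a power of $\sigma$. But $\sigma$ is the restriction of an inner automorphism of $\Map(L)$, so the class already vanishes in $H_*(\Map(L))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Fix $j>0$, and take $A=D_m$ with $4m-2\geq r(j)$. The pieces $S_C$ all have genus $4m-1$. Let $\cF(A)^0$ be the component of $s(S)$ in $\cF(A)$.

For the ray, $\partial\otimes\mathrm{id}$ is injective with any coefficients. By \eqref{eq:cofibre}, the map $\cF\to\cB(T^1)$ is zero on homotopy groups, and hence so is $\cF\to\cB(A)$. So $\cF(A)^0\to\cF^0$ is surjective on homotopy groups. It is the inclusion of a fibre of an infinite loop map, so after a translation it is itself an infinite loop map. The reduced homology of $\cF^0\simeq\prod_iK(V,2i)$ is additively generated by Pontryagin products of Hurewicz classes. Hence $\cF(A)^0\to\cF^0$ is surjective on integral homology. By Proposition \ref{prop:piece} and Theorem \ref{thm:A}, the map
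\[
H_j\Bigl(\bprod_C\pi_0\Diff_\partial(S_C)\Bigr)\longrightarrow H_j(\Mod(L))
\]
is surjective.

Identify $L$ with a plane with handles, so that the pieces $S_C$ are a round disc and a sequence of concentric annuli, each with handles. We may arrange, in the same way for every annulus, that one handle of each piece lies in the lower half-plane and all other handles of $L$ lie in the upper half-plane $H$. Choose $\Sigma_C\subset S_C\cap H$ of genus $4m-2$ with one boundary component, again in the same way for every annulus. By Theorem \ref{thm:known}(2), the displayed map remains surjective when each $S_C$ is replaced by $\Sigma_C$. Thus every class in $H_j(\Mod(L))$ comes from a subgroup supported in $H$, and Lemma \ref{lem:half} applies.
\end{proof}

\section{Some open problems}\label{s:open}

The construction of $X_T$ makes sense for any connected graph of bounded valence. Lemma \ref{lem:net} uses the fact that a tree can be cut into bounded pieces along widely separated bands, which fails in general.

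\begin{ques}
For the surface modelled on the Cayley graph of $\bZ^d$, does the group of bounded mapping classes have the homology of the infinite loop space of uniformly finite homology with coefficients in $\MT$?
\end{ques}

For $d\geq3$, the group $\pi_{-2}\MT\cong\bZ$ would contribute to the answer in positive degrees.

\begin{ques}
What is the homology of the full modular group $\Mod(X_T)$ when $T$ is a regular tree of valence at least three?
\end{ques}

Finally, our proof uses boundedness to commute products with homology equivalences. An unrestricted product is not a filtered colimit of finite products, so this step is not available for $\Map(L)$.

\begin{ques}
What are the groups $H_j(\Map(L);\bZ)$, up to isomorphism?
\end{ques}

\appendix

\section{Uniformly finite homology of trees}

The following facts are close to those of \cite{BW92}; we include proofs in the form that we need.

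\begin{prop}\label{prop:uf}
The group $V_T$ is a rational vector space. Its dimension is $\fc$ if $T$ is amenable and zero otherwise. The group $\Phi_T$ is free abelian, of rank $n-1$ if $T$ has $n<\infty$ ends and of rank $\fc$ otherwise.
\end{prop}

\begin{proof}
Let $q$ be a prime and let $\partial_q$ be the reduction of $\partial$ modulo $q$. By the snake lemma, $q$ acts invertibly on $V_T$ provided that $\partial_q$ is surjective and every element of $\ker\partial_q$ lifts to $\Phi_T$. Surjectivity follows by solving downwards from the root, since every vertex has a child.

We also lift a mod-$q$ flow downwards, using integers in $(-q,q)$. Suppose that the value $c\in(-q,q)$ enters a vertex, where $c=0$ at the root. Let $c_1,\ldots,c_l\in(0,q)$ represent the non-zero outgoing residues. If $l=0$ then $c=0$, and there is nothing to choose. Otherwise, replacing the $c_i$ one at a time by $c_i-q$ lowers their sum in steps of $q$ from a positive number to a negative one. All these sums are congruent to $c$, so one of them equals $c$. This proves that $V_T$ is uniquely divisible.

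If $T$ is non-amenable then $V_T=0$ by \cite[Theorem 3.1]{BW92}. If it is amenable, choose a sequence of pairwise disjoint F{\o}lner sets. Taking an ultralimit of averages over them defines a homomorphism $V_T\to\bR$. Every number in $[0,1]$ is the image of a $\{0,1\}$-valued function, so $V_T$ has cardinality, and hence dimension, $\fc$.

The group $\ell^\infty(T^1)$ is free abelian by N\"obeling's theorem \cite{Nobeling}, and hence so is its subgroup $\Phi_T$. If there are $n<\infty$ ends, a flow is determined by its values on the $n$ terminal rays, subject only to their sum being zero. If there are infinitely many ends, some ray has infinitely many branches leaving it. Joining these in consecutive pairs gives infinitely many edge-disjoint lines, and hence $\fc$ different bounded flows.
\end{proof}

\section{Homotopies of subsurfaces}

\begin{lem}\label{lem:surfaces}
Let $W,W'$ be vertices of $\cM_1(A)$ and let $C$ be a piece of $A$. Let $f_0,f_1\colon K\to W'$ be homotopic maps from a finite connected complex, with non-abelian image on fundamental groups.
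\begin{enumerate}
\item Any two homotopies from $f_0$ to $f_1$ are homotopic relative to their endpoints.
\item If $f_0$ and $f_1$ land in a compact connected union $U$ of pieces and walls, then they are homotopic in $U$.
\item If $u\in\Diff_\partial(W_C)$ and $u\cup\mathrm{id}\colon W_C^+\to W$ is homotopic to the inclusion, then $u$ is isotopic to the identity relative to the boundary.
\item Let $f\colon W\to W'$ be an orientation-preserving homeomorphism whose restriction to each wall adjacent to $C$ is homotopic to the inclusion. Then $f|_{W_C^+}\simeq u\cup\mathrm{id}$ for some diffeomorphism $u\colon W_C\to W'_C$ equal to the identity near the boundary.
\end{enumerate}
\end{lem}

\begin{proof}
All pieces and walls have positive genus. So the boundary curves of the walls are essential and pairwise non-isotopic, and connected unions of pieces and walls are $\pi_1$-injective.

(1) The surface $W'$ is aspherical, so the fundamental group of the mapping space at $f_0$ is the centraliser of the image of $\pi_1K$. A non-abelian subgroup of a free group has trivial centraliser.

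(2) The group $\pi_1W'$ acts on the tree dual to $\partial U$, with cyclic edge stabilisers and with $\pi_1U$ as a vertex stabiliser. A non-abelian subgroup fixes at most one vertex. So an element conjugating $(f_0)_*$ to $(f_1)_*$ lies in $\pi_1U$.

(3) Choose a basepoint in an adjacent wall. The map $u\cup\mathrm{id}$ acts on $\pi_1W_C^+\subset\pi_1W$ as conjugation by an element that centralises the fundamental group of this wall. That element is trivial. Cap off $W_C^+$ with discs. The extension of $u$ acts trivially on the fundamental group of the resulting closed surface, so it is isotopic to the identity. The complement of $W_C$ in this closed surface is a union of one-holed tori, so $\pi_0\Diff_\partial(W_C)$ injects into its mapping class group \cite[Theorem 3.18]{FM}.

(4) Homotopic essential simple closed curves are isotopic, and this holds simultaneously for finite systems of disjoint, pairwise non-isotopic curves; see \cite{Epstein} and \cite[Lemma 2.9]{FM}. So, after an isotopy, $f$ preserves each oriented boundary curve of each wall adjacent to $C$. As it preserves orientation, it then preserves these walls. By (2), its restriction to each of them is homotopic to the identity within the wall, and hence isotopic to the identity. After a further isotopy, $f$ is the identity on a neighbourhood of these walls. It then carries $W_C$ onto $W'_C$, and we isotope this homeomorphism to a diffeomorphism relative to a collar.
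\end{proof}

\end{document}
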